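\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,mathtools,cite}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\kC}{\mathcal C}
\newcommand{\kD}{\mathcal D}
\newcommand{\p}{\partial}
\newcommand{\0}{\Omega}
\newcommand{\wt}{\widetilde}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Navier--Stokes equations with horizontal viscosity]{Global weak solutions to the forced Navier--Stokes equations with only horizontal viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
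We study the three-dimensional Navier--Stokes equations on the torus with viscosity in the two horizontal directions only. The energy inequality gives no compactness in the vertical variable, and Leray's existence theorem has had no counterpart for this system. We prove that an arbitrarily small additive noise, which may act on a single Fourier mode, removes the obstruction: almost surely, every $L_2$-initial velocity generates a global Leray--Hopf solution. The same holds for a residual set of deterministic forces in the energy class. The proof shows that Leray's approximations converge to a solution whenever the limiting vertical velocity has no horizontal plateaus, and that such forces exclude plateaus. The unforced problem is reduced to this condition, but is not solved.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{Sec:1}

This paper is concerned with the system
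\begin{subequations}\label{PB}
\begin{equation}\label{EE}
\left.
\arraycolsep=1.4pt
\begin{array}{rcl}
\p_tu+u\cdot\nabla u-\Delta_hu+\nabla p&=&F+\p_t\Phi,\\[1ex]
\dv u&=&0
\end{array}
\right\}\quad\text{in $\0$, $t>0$,}
\end{equation}
on the torus
\[
\0\coloneqq\{(x,z)\,:\,x=(x_1,x_2)\in\T^2,\ z\in\T\},\qquad\T\coloneqq\R/2\pi\Z,
\]
together with the initial condition
\begin{equation}\label{IC}
u(0)=u_0.
\end{equation}
\end{subequations}
The velocity $u=(v,w)$ has a horizontal part $v=(v_1,v_2)$ and a vertical part $w$. The operators $\nabla_h$, $\dv_h$, and $\Delta_h$ act only on $x$, and the viscosity has been scaled to one. The flow is driven by a body force $F$ and by the time derivative of a continuous path $\Phi$, for instance a Wiener process.

System \eqref{PB} models geophysical flows, in which the vertical eddy viscosity is much smaller than the horizontal one. Its analysis goes back to Chemin, Desjardins, Gallagher, and Grenier \cite{CDGG00}. For data with at least half a vertical derivative, in a suitable Besov sense, there are unique local solutions, and these are global for small data \cite{CDGG00,If02,Pa05,Pa05b}. For large data even the existence of global weak solutions is a long-standing question. The compactness arguments of Leray \cite{Le34} and, in the stochastic case, of Flandoli and G\k{a}tarek \cite{FG95} break down, since the energy does not control vertical oscillations or concentrations of $v$, see \cite[Chapter~6]{BCD11}. The closest global result we know is due to Bessaih and Millet \cite{BM18}. They treat the stochastic equations with an additional superlinear damping term and assume that $\p_zu_0\in L_2$. Large global solutions have also been obtained for planar and hydrostatic models with horizontal dissipation \cite{CLT16,LZZ21,LY26,LT26}, in each case by propagating a vertical derivative. We are not aware of any force, random or deterministic, for which \eqref{PB} was known to be globally solvable for all smooth $u_0$.

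Our use of incompressibility has a parallel in the approach of Matioc and Roberti \cite{MR23} to a model for atmospheric waves (for large strong solutions to that model see \cite{LMW26}). They write the vertical velocity as a vertical primitive of the horizontal divergence, so that it is controlled by the dissipation. Transport then drops out of the energy balance, the linear terms are absorbed by a factor $e^{-\gamma t}$, and weak solutions follow from a two-step approximation. For \eqref{PB} the corresponding relation is
\begin{equation}\label{w}
w(x,z)=w(x,0)-\int_0^z\dv_hv(x,s)\dd s,\qquad\text{that is,}\qquad\p_zw=-\dv_hv.
\end{equation}
In \cite{MR23} the horizontal velocity is compact and the vertical one converges only weakly. Here the roles are reversed. By \eqref{w}, the horizontal dissipation controls the full gradient of $w$, so $w$ is compact. The equation for $v$ can therefore be read as a transport equation in the variables $(t,z)$, with a strongly convergent speed $w$ that depends on the parameter $x$. If this dependence is nowhere trivial, then thin layers are tilted and exposed to the horizontal viscosity.

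\subsection{Main results}
Let $H\coloneqq\{u\in L_2(\0)^3:\dv u=0\}$ and $V^s\coloneqq(1-\Delta_h)^{-s/2}H$ for $s\in\R$. We write $\langle\cdot,\cdot\rangle$ for the $L_2$-pairing and $Q_T\coloneqq(0,T)\times\0$. The admissible data are
\begin{equation}\label{data}
u_0\in H,\qquad F\in L_{2,\loc}([0,\infty),V^{-1}),\qquad\Phi\in\kC,
\end{equation}
where $\kC\coloneqq\{\Phi\in{\rm C}([0,\infty),H\cap H^4(\0)):\Phi(0)=0\}$ carries the topology of locally uniform convergence. A weakly continuous function $u:[0,\infty)\to H$ with $u\in L_{2,\loc}([0,\infty),V^1)$ is a \emph{global Leray--Hopf solution} to \eqref{PB} if, with $U\coloneqq u-\Phi$, we have
\begin{equation}\label{weak}
\langle U(t)-u_0,\varphi\rangle=\int_0^t\big[\langle u\cdot\nabla\varphi,u\rangle-\langle\nabla_hu,\nabla_h\varphi\rangle+\langle F,\varphi\rangle\big]\dd\tau
\end{equation}
for all $t\geq0$ and all smooth $\varphi\in H$, and
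\begin{equation}\label{EI}
\frac12\|U(t)\|_2^2+\int_0^t\langle\nabla_hu,\nabla_hU\rangle\dd\tau\leq\frac12\|u_0\|_2^2+\int_0^t\big[\langle F,U\rangle-\langle u\cdot\nabla\Phi,u\rangle\big]\dd\tau
\end{equation}
for all $t\geq0$. When $\Phi=0$, this is the usual energy inequality.

Our first result concerns the stochastic problem. Let $W_k$, $k\geq1$, be independent Brownian motions and set
\begin{equation}\label{noise}
\Phi\coloneqq\sum_k\sigma_kW_k,\qquad\text{where}\quad\sigma_k\in H\cap H^4(\0),\quad\sum_k\|\sigma_k\|_{H^4}^2<\infty.
\end{equation}
We assume that the vertical components $\sigma_{k,3}$ satisfy
\begin{equation}\label{ND}
\sum_k|\nabla_h\sigma_{k,3}|^2>0\qquad\text{almost everywhere in $\0$.}
\end{equation}
An example is $\Phi=\kappa(0,0,\sin x_1)W_1$ with any $\kappa\neq0$.

\begin{thm}[Additive noise]\label{MT1}
Assume \eqref{noise} and \eqref{ND}.
\begin{itemize}
\item[(i)] Almost every path of $\Phi$ has the following property: for all $u_0\in H$ and all $F\in L_{2,\loc}([0,\infty),H)$, problem \eqref{PB} has a global Leray--Hopf solution.
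\item[(ii)] For all such $u_0$ and $F$ there is a global martingale solution. More precisely, some probability space carries processes $\wt u$ and $\wt\Phi$ such that $\wt\Phi$ has the law of $\Phi$, $\wt u$ is almost surely a global Leray--Hopf solution driven by $\wt\Phi$, and $\wt\Phi(s+\cdot)-\wt\Phi(s)$ is independent of $(\wt u,\wt\Phi)|_{[0,s]}$ for each $s\geq0$.
\end{itemize}
\end{thm}

Our second result is deterministic. It involves the time-independent force
\begin{equation}\label{Fstar}
F_*\coloneqq\Big(0,0,\sum_{j\geq1}j\cos\big(2^{j^2}x_1\big)\Big),
\end{equation}
which belongs to $V^{-s}$ for every $s>0$.

\begin{thm}[Generic forces]\label{MT2}
Let $\Phi=0$ and $s\in(0,1]$. Let $\mathbb F$ be either $L_{2,\loc}([0,\infty),V^{-s})$ or the space $V^{-s}$ of time-independent forces. There is a dense $G_\delta$-set $\mathcal G\subset\mathbb F$ such that \eqref{PB} has a global Leray--Hopf solution for all $F\in\mathcal G$ and all $u_0\in H$. Moreover, $F_0+\kappa F_*\in\mathcal G$ whenever $F_0\in\mathbb F\cap L_{2,\loc}([0,\infty),H)$ and $\kappa\neq0$.
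\end{thm}

Generic existence results such as \cite{Ga26} for the planar Euler equations start from a dense set of data with global strong solutions. No such set is known for \eqref{PB}, and none is used here. We stress that our theorems do not cover $F=\Phi=0$. In that case we only obtain the conditional statement of Theorem~\ref{T:C}. We make no claim about uniqueness.

In Section~\ref{Sec:2} we prove, for arbitrary data \eqref{data}, that a limit of Leray's approximations solves \eqref{PB} if the horizontal level sets of $w$ have measure zero. Oscillations are excluded by a commutation relation in the manner of Tartar \cite{Ta79}. This step is a form of velocity averaging \cite{GLPS88,Bo02}, with $x$ as the kinetic variable. Concentrations may persist, but they cancel in the equation, a phenomenon found by DiPerna and Majda \cite{DM88} for the Euler equations. To see this we renormalize the velocity, an idea used by Lacroix-Violet and Vasseur \cite{LV18} for compressible flows. In Section~\ref{Sec:3} we show that the nonlinear part of $w$ is slightly more regular than the linear response to the force. It therefore cannot flatten this response on a set of positive measure.

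\section{Compactness of approximate solutions to \eqref{PB}}\label{Sec:2}

We fix data \eqref{data} and a sequence $\Phi_n\to\Phi$ in $\kC$. Let $J_n$ denote convolution on $\0$ with a standard mollifier of width $1/n$. Following \cite{Le34}, we regularize \eqref{PB} by
\begin{equation}\label{PBn}
\left.
\begin{array}{r}
\p_tU_n+b_n\cdot\nabla u_n-\Delta_hu_n+\nabla p_n=J_nF,\qquad\dv U_n=0,\\[1ex]
u_n=U_n+\Psi_n,\qquad\Psi_n\coloneqq J_n\Phi_n,\qquad b_n\coloneqq J_nu_n,\\[1ex]
U_n(0)=J_nu_0.
\end{array}
\right\}
\end{equation}
We write $u_n=(v_n,w_n)$ and $b_n=(b_{n,h},b_{n,3})$. Note that $\Psi_n\to\Phi$ in $\kC$.

We call $u=(v,w)$ a \emph{Leray limit} if, for some choice of $(\Phi_n)$, a subsequence of $(u_n)$ converges to $u$ in ${\rm C}([0,\infty),H^{-1}(\0))$. Its \emph{flat set} is
\begin{equation}\label{flat}
S_T\coloneqq\big\{(t,x,z)\in Q_T\,:\,|\{x'\in\T^2:w(t,x',z)=w(t,x,z)\}|>0\big\},
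\end{equation}
where $|\cdot|$ is the Lebesgue measure and a Borel representative of $w$ is used. The main result of this section is the following criterion.

\begin{thm}\label{T:C}
For all data \eqref{data} there exists a Leray limit. Every Leray limit with $|S_T|=0$ for all $T>0$ is a global Leray--Hopf solution to \eqref{PB}.
\end{thm}

We prove it in Section~\ref{SS:23}, after collecting the necessary tools and estimates. Throughout, $T>0$ is arbitrary. The constants $C$ may depend on $T$, on $\|u_0\|_2$, on the norm of $F$, and on $\sup_n\|\Phi_n\|_{{\rm C}([0,T],H^4)}$, but not on $n$ or on the dyadic index $j$.

\subsection{Preliminaries}
For scalar or vector valued $g$ we set
\[
\|g\|_V^2\coloneqq\|g\|_2^2+\|\nabla_hg\|_2^2,\qquad\tn{g}^2\coloneqq\int_0^T\|g\|_V^2\dd t,\qquad\|g\|_X\coloneqq\int_\T\|g(\cdot,z)\|_{L_{4/3}(\T^2)}\dd z.
\]
Ladyzhenskaya's inequality on $\T^2$ and H\"older's inequality in $z$ give
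\begin{equation}\label{prod}
\|g_1\nabla_hg_2\|_X\leq C\|g_1\|_2^{1/2}\|g_1\|_V^{1/2}\|g_2\|_V.
\end{equation}

Choose a radial function $\psi\in{\rm C}_0^\infty(\{1/2<|\xi|<2\})$ on $\R^2$ with $\sum_{j\geq0}\psi(2^{-j}\xi)=1$ for $|\xi|\geq1$. Choose also a radial $\wt\psi\in{\rm C}_0^\infty(\{1/4<|\xi|<4\})$ which equals $1$ on the support of $\psi$. For $j\geq0$, let $P_j$ and $\wt P_j$ be the Fourier multipliers in $x$ with symbols $\psi(2^{-j}\xi)$ and $\wt\psi(2^{-j}\xi)$. Then $\sum_jP_jg=g$ if $g$ has zero horizontal mean. We use the following standard facts on $\T^2$, see \cite[Chapter~2]{BCD11} and \cite[Chapter~3]{ST87}. The $P_j$ are uniformly bounded in $L_q$ for $1\leq q\leq\infty$, and
\begin{gather}
\|\nabla_h^mP_jg\|_1\leq C_m2^{jm}\|P_jg\|_1,\qquad\|e^{t\Delta_h}P_jg\|_1\leq Ce^{-c4^jt}\|P_jg\|_1,\label{LP1}\\
\sum_j\|P_jg\|_{4/3}^2\leq C\|g\|_{4/3}^2.\notag
\end{gather}
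The last estimate and Minkowski's inequality yield, for functions on $Q_T$,
\begin{equation}\label{LP2}
\sum_j\|P_jg\|_{L_1(0,T;X)}^2\leq C\|g\|_{L_1(0,T;X)}^2.
\end{equation}

Riesz transforms are not bounded in $X$. The next lemma is a substitute for operators that contain a horizontal derivative. We write $\p_3\coloneqq\p_z$.

\begin{lemma}\label{L:R}
Let $i\in\{1,2\}$, $k\in\{1,2,3\}$, and $R_j\coloneqq\wt P_j\p_i\p_k(-\Delta)^{-1}$. Then
\[
\|R_jg\|_X\leq C\|g\|_X\qquad\text{and}\qquad\|R_jg\|_{L_{4/3}(\0)}\leq C2^{j/4}\|g\|_X.
\]
\end{lemma}
\begin{proof}
The operator $R_j$ is the convolution with the periodization of $2^{3j}K(2^j\cdot)$. Up to a constant factor, the Fourier transform of $K$ in $x$ is
\[
\wt\psi(\xi)\frac{\xi_i\xi_k}{|\xi|}e^{-|\xi||z|}\quad\text{if $k\leq2$},\qquad\wt\psi(\xi)\,\xi_i\operatorname{sign}(z)e^{-|\xi||z|}\quad\text{if $k=3$}.
\]
Three integrations by parts in $\xi$ give $|K(x,z)|\leq C(1+|x|)^{-3}e^{-|z|/8}$. Let $k_j(z)$ be the $L_1(\T^2)$-norm of the periodized kernel at height $z$. Then $\|k_j\|_{L_1(\T)}\leq C$ and $\|k_j\|_{L_\infty(\T)}\leq C2^j$, hence $\|k_j\|_{L_{4/3}(\T)}\leq C2^{j/4}$. Both claims follow from Young's inequality, applied first in $x$ and then in $z$.
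\end{proof}

We also need the div-curl lemma \cite{Mu78,Ta79}, combined with Murat's lemma \cite{Mu81}; see also \cite{Ev90}.

\begin{lemma}[Murat, Tartar]\label{L:DC}
Let $D\coloneqq(0,T)\times\T$ and $q>2$. Assume that $(A_n,B_n)\rightharpoonup(A,B)$ and $(A_n',B_n')\rightharpoonup(A',B')$ in $L_q(D)^2$. Assume further that each of the sequences $\p_tA_n+\p_zB_n$ and $\p_tA_n'+\p_zB_n'$ is the sum of a bounded sequence of measures and a convergent sequence in $H^{-1}(D)$. Then
\[
(A_n-A)(B_n'-B')-(A_n'-A')(B_n-B)\to0\qquad\text{in the sense of distributions.}
\]
\end{lemma}

\subsection{A priori estimates}
We first solve \eqref{PBn} by a Galerkin scheme.

\begin{lemma}\label{L:E}
Problem \eqref{PBn} has a unique solution with $U_n\in H^1(0,T;H^m(\0))$ for all $m\in\N$ and $T>0$. The map $\Phi_n\mapsto u_n$ is continuous from $\kC$ to ${\rm C}([0,\infty),H)$, and $u_n|_{[0,t]}$ depends only on $\Phi_n|_{[0,t]}$. Moreover,
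\begin{equation}\label{bound}
\sup_{[0,T]}\|u_n\|_2+\tn{u_n}+\|\p_tU_n\|_{L_2(0,T;H^{-3})}\leq C.
\end{equation}
\end{lemma}
\begin{proof}
We test \eqref{PBn} with $U_n=u_n-\Psi_n$. Since $\dv b_n=0$, this gives
\begin{equation}\label{En}
\frac12\frac{\rm d}{{\rm d}t}\|U_n\|_2^2+\langle\nabla_hu_n,\nabla_hU_n\rangle=\langle J_nF,U_n\rangle-\langle b_n\cdot\nabla\Psi_n,u_n\rangle.
\end{equation}
As $(\Psi_n)$ is bounded in ${\rm C}([0,T],{\rm C}^2(\0))$, there is a constant $\gamma>0$, independent of $n$, such that
\[
\frac{\rm d}{{\rm d}t}\Big[e^{-\gamma t}\big(1+\|U_n\|_2^2\big)\Big]+e^{-\gamma t}\|U_n\|_V^2\leq\|F\|_{V^{-1}}^2\qquad\text{on $(0,T)$.}
\]
This bounds the first two terms in \eqref{bound}. The third is bounded by the equation, because the products of components of $b_n$ and $u_n$ are bounded in $L_\infty(0,T;L_1(\0))$ and $L_1(\0)\hookrightarrow H^{-2}(\0)$.

For fixed $n$ we have $\|b_n\|_{{\rm C}^m}\leq C_{n,m}\|u_n\|_2$. Differentiating the equation, we thus obtain
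\[
\frac{\rm d}{{\rm d}t}\|U_n\|_{H^m}^2\leq C_{n,m}\big(1+\|U_n\|_{H^m}^2\big)+\|J_nF\|_{H^m}^2.
\]
These estimates hold equally for the Galerkin approximations by divergence free trigonometric polynomials. A subsequence of them therefore converges to a solution with the stated regularity. Finally, the $L_2$-estimate for the difference of two solutions and Gronwall's lemma give
\[
\|U_n(t)-U_n'(t)\|_2\leq C_n\|\Phi_n-\Phi_n'\|_{{\rm C}([0,t],H^4)},\qquad t\leq T,
\]
for $\Phi_n,\Phi_n'$ in a bounded set. The remaining claims follow.
\end{proof}

By \eqref{bound} and \cite[Corollary~4]{Si87}, the sequence $(u_n)$ is relatively compact in ${\rm C}([0,\infty),H^{-1}(\0))$. Hence Leray limits exist. From now on $u=(v,w)$ is one of them, $U\coloneqq u-\Phi$, and $n$ runs through the corresponding subsequence. Then $u$ is weakly continuous in $H$, $u_n(t)\rightharpoonup u(t)$ in $H$ for all $t$, and
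\begin{equation}\label{cv1}
u_n\rightharpoonup u,\quad b_n\rightharpoonup u,\quad\nabla_hu_n\rightharpoonup\nabla_hu\qquad\text{in $L_2(Q_T)$.}
\end{equation}
By \eqref{w}, both $w_n$ and $b_{n,3}$ are bounded in $L_2(0,T;H^1(\0))$. They converge to $w$ in ${\rm C}([0,T],H^{-1}(\0))$, so interpolation gives
\begin{equation}\label{cv2}
w_n\to w\quad\text{and}\quad b_{n,3}\to w\quad\text{in $L_2(Q_T)$},\qquad w\in L_{10/3}(Q_T).
\end{equation}
The same relation removes all vertical derivatives from the source of the pressure.

\begin{lemma}\label{L:P}
For $i\in\{1,2\}$ and $\eta\in L_\infty(Q_T)$ with $\tn\eta<\infty$ we have
\begin{equation}\label{P1}
\Big|\int_{Q_T}\eta\,\p_ip_n\Big|\leq C\|\eta\|_\infty^{1/2}\tn\eta^{1/2}.
\end{equation}
Furthermore,
\begin{equation}\label{P2}
\sum_j\Big(\|P_j\p_zp_n\|_{L_1(Q_T)}^2+\|P_j(b_n\cdot\nabla w_n)\|_{L_1(Q_T)}^2\Big)\leq C.
\end{equation}
\end{lemma}
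\begin{proof}
Since $F$ and $\Psi_n$ are divergence free, we have $-\Delta p_n=\dv(b_n\cdot\nabla u_n)=\dv f_n$, where
\begin{align*}
f_{n,i}&\coloneqq\dv_h(b_{n,h}v_{n,i}),\qquad i\in\{1,2\},\\
f_{n,3}&\coloneqq\dv_h(b_{n,h}w_n+b_{n,3}v_n)+\p_z(b_{n,3}w_n).
\end{align*}
Recall that $\p_zw_n=-\dv_hv_n$ and $\p_zb_{n,3}=-\dv_hb_{n,h}$. Thus $f_n$ and $b_n\cdot\nabla w_n$ are sums of terms $\pm g_1\p_ig_2$, with $i\in\{1,2\}$ and with $g_1,g_2$ components of $u_n$ or $b_n$. By \eqref{prod} and \eqref{bound},
\begin{equation}\label{fn}
\|f_n\|_{L_{4/3}(0,T;X)}+\|b_n\cdot\nabla w_n\|_{L_{4/3}(0,T;X)}\leq C.
\end{equation}

For $i\in\{1,2\}$, Lemma~\ref{L:R} now gives $\|\wt P_j\p_ip_n\|_{L_{4/3}(Q_T)}\leq C2^{j/4}$. On the other hand,
\[
\|P_j\eta\|_{L_4(Q_T)}\leq\|P_j\eta\|_{\infty}^{1/2}\|P_j\eta\|_{L_2(Q_T)}^{1/2}\leq C2^{-j/2}\|\eta\|_\infty^{1/2}\tn\eta^{1/2}.
\]
As $\p_ip_n$ has zero horizontal mean, $\int\eta\,\p_ip_n=\sum_j\int P_j\eta\,\wt P_j\p_ip_n$. Summation over $j$ proves \eqref{P1}.

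On the range of $P_j$ we have $\p_z^2(-\Delta)^{-1}=-1-\Delta_h(-\Delta)^{-1}$. Hence Lemma~\ref{L:R} also gives $\|P_j\p_zp_n\|_X\leq C\|P_jf_n\|_X$. Now \eqref{P2} follows from \eqref{LP2} and \eqref{fn}.
\end{proof}

\subsection{The proof of Theorem~\ref{T:C}}\label{SS:23}
Fix $i\in\{1,2\}$ and set $\theta_n\coloneqq U_{n,i}$ and $\theta\coloneqq U_i$. Then
\[
\p_t\theta_n+b_n\cdot\nabla\theta_n-\Delta_h\theta_n=G_n\coloneqq(J_nF+\Delta_h\Psi_n-b_n\cdot\nabla\Psi_n)_i-\p_ip_n.
\]
By \eqref{bound} and \eqref{P1},
\begin{equation}\label{G}
\Big|\int_{Q_T}\eta\,G_n\Big|\leq C\big(\tn\eta+\|\eta\|_\infty^{1/2}\tn\eta^{1/2}\big).
\end{equation}
Let $\beta\in{\rm C}^\infty(\R)$ have bounded first and second derivatives. For $\varphi\in{\rm C}_0^\infty(Q_T)$ the chain rule gives
\begin{equation}\label{ren}
\int_{Q_T}\beta(\theta_n)\big(\p_t\varphi+b_n\cdot\nabla\varphi+\Delta_h\varphi\big)=\int_{Q_T}\varphi\big(\beta''(\theta_n)|\nabla_h\theta_n|^2-\beta'(\theta_n)G_n\big).
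\end{equation}
Choose $\beta_1\in{\rm C}^\infty(\R)$ with $\beta_1(s)=s$ on $[-1,1]$, $\beta_1'\in{\rm C}_0^\infty(\R)$, and $0\leq\beta_1'\leq1$. For $\lambda\geq1$ set
\[
\beta_\lambda(s)\coloneqq\lambda\beta_1(s/\lambda),\qquad\omega_\lambda(s)\coloneqq s-\beta_\lambda(s).
\]
Then $\beta_\lambda$ is bounded, and
\begin{equation}\label{om}
|\omega_\lambda(s)|\leq s^2/\lambda,\qquad|\omega_\lambda'(s)|\leq\min\{1,|s|/\lambda\},\qquad|\omega_\lambda''(s)|\leq C/\lambda.
\end{equation}

The first lemma shows that large values of $\theta_n$ do not contribute to the divergence of the momentum flux. The flux itself need not be equi-integrable.

\begin{lemma}[Cancellation of concentrations]\label{L:conc}
For each $\varphi\in{\rm C}_0^\infty(Q_T)$ there is a constant $C_\varphi$ such that
\[
\Big|\int_{Q_T}\omega_\lambda(\theta_n)\,b_n\cdot\nabla\varphi\Big|\leq C_\varphi\lambda^{-1/2}\qquad\text{for all $n$ and all $\lambda\geq1$.}
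\]
\end{lemma}
\begin{proof}
We use \eqref{ren} with $\beta=\omega_\lambda$. By \eqref{om} and \eqref{bound}, the terms containing $\p_t\varphi$, $\Delta_h\varphi$, and $\omega_\lambda''$ are bounded by $C_\varphi/\lambda$. The function $\eta\coloneqq\varphi\,\omega_\lambda'(\theta_n)$ satisfies $\|\eta\|_\infty\leq C_\varphi$ and $\tn\eta\leq C_\varphi/\lambda$. By \eqref{G}, the term containing $G_n$ is bounded by $C_\varphi\lambda^{-1/2}$.
\end{proof}

The second lemma is the only place where the assumption on the flat set is used.

\begin{lemma}[Absence of oscillations]\label{L:osc}
If $|S_T|=0$, then $\theta_n\to\theta$ in $L_1(Q_T)$.
\end{lemma}
\begin{proof}
By \eqref{om}, $\|\theta_n-\beta_\lambda(\theta_n)\|_{L_1(Q_T)}\leq C/\lambda$, and we know that $\theta_n\rightharpoonup\theta$. It is therefore enough to show, for fixed $\lambda$, that $a_n\coloneqq\beta_\lambda(\theta_n)$ is relatively compact in $L_2(Q_T)$. From any subsequence we may extract another one along which $a_n\to a$ weakly-$*$ in $L_\infty(Q_T)$ and, with $e_n\coloneqq a_n-a$,
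\[
\Gamma_n(t,z,x,x')\coloneqq e_n(t,x,z)\,e_n(t,x',z)\to\Gamma\qquad\text{weakly-$*$ in $L_\infty(D\times\T^2\times\T^2)$.}
\]
Note that $\tn{e_n}\leq C$.

For $\phi\in{\rm C}^\infty(\T^2)$ we define functions on $D=(0,T)\times\T$ by
\[
A_n\coloneqq\int_{\T^2}\phi\,a_n\dd x,\qquad B_n\coloneqq\int_{\T^2}\phi\,wa_n\dd x,\qquad\widehat B_n\coloneqq\int_{\T^2}\phi\,b_{n,3}a_n\dd x.
\]
We apply \eqref{ren} with $\beta=\beta_\lambda$ and $\varphi=\phi(x)\zeta(t,z)$, where $\zeta\in{\rm C}_0^\infty(D)$. The function $\eta\coloneqq\varphi\beta_\lambda'(\theta_n)$ satisfies $\|\eta\|_\infty+\tn\eta\leq C_\phi\|\zeta\|_\infty$. Hence \eqref{bound} and \eqref{G} give
\[
\Big|\int_D\big(A_n\p_t\zeta+\widehat B_n\p_z\zeta\big)\Big|\leq C_{\phi,\lambda}\|\zeta\|_\infty.
\]
Thus $\p_tA_n+\p_z\widehat B_n$ is a bounded sequence of measures. By \eqref{cv2}, $B_n-\widehat B_n\to0$ in $L_2(D)$, and $(A_n,B_n)$ is bounded in $L_{10/3}(D)^2$. Its weak limit is obtained by replacing $a_n$ with $a$.

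Let $(A_n',B_n')$ be defined in the same way with a second function $\phi'\in{\rm C}^\infty(\T^2)$. Lemma~\ref{L:DC} applies to these two pairs, and its conclusion reads
\[
\int_D\int_{\T^2}\int_{\T^2}\zeta(t,z)\,\phi(x)\,\phi'(x')\big[w(t,x',z)-w(t,x,z)\big]\Gamma_n\to0.
\]
Since $\zeta$, $\phi$, and $\phi'$ are arbitrary,
\begin{equation}\label{comm}
\big[w(t,x',z)-w(t,x,z)\big]\,\Gamma(t,z,x,x')=0\qquad\text{almost everywhere.}
\end{equation}
By Fubini's theorem and $|S_T|=0$, the first factor is nonzero almost everywhere. Hence $\Gamma=0$.

Finally, let $\chi_r$ be a mollifier of width $r$ on $\T^2$, and let $*$ denote convolution in $x$. Then $\|e_n-\chi_r*e_n\|_{L_2(Q_T)}\leq Cr\tn{e_n}$, and therefore
\[
\|e_n\|_{L_2(Q_T)}^2\leq Cr+\int_D\int_{\T^2}\int_{\T^2}\chi_r(x-x')\,\Gamma_n.
\]
Letting $n\to\infty$ and then $r\to0$, we conclude that $e_n\to0$ in $L_2(Q_T)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:C}]
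The existence of Leray limits was shown above. Assume that $|S_T|=0$. By Lemma~\ref{L:osc}, $\beta_\lambda(\theta_n)\to\beta_\lambda(\theta)$ in $L_2(Q_T)$ for each $\lambda$. Together with \eqref{cv1} and Lemma~\ref{L:conc}, this gives
\[
\limsup_{n\to\infty}\Big|\int_{Q_T}\theta_n\,b_n\cdot\nabla\varphi-\int_{Q_T}\beta_\lambda(\theta)\,u\cdot\nabla\varphi\Big|\leq C_\varphi\lambda^{-1/2},\qquad\varphi\in{\rm C}_0^\infty(Q_T).
\]
We let $\lambda\to\infty$, using that $\beta_\lambda(\theta)\to\theta$ in $L_2(Q_T)$. The remaining parts of $u_n$, namely $w_n$ and the horizontal components of $\Psi_n$, converge strongly in $L_2(Q_T)$. We obtain
\begin{equation}\label{NL}
\int_0^T\langle b_n\cdot\nabla\varphi,u_n\rangle\dd t\to\int_0^T\langle u\cdot\nabla\varphi,u\rangle\dd t
\end{equation}
for all $\varphi\in{\rm C}_0^\infty(Q_T)^3$. Both sides are bounded by $C\|\varphi\|_{L_1(0,T;{\rm C}^1(\0))}$. By density, \eqref{NL} holds for all $\varphi\in L_1(0,T;{\rm C}^1(\0)^3)$.

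We now test \eqref{PBn} with a smooth $\varphi\in H$ and integrate over $(0,t)$. By \eqref{cv1}, and by \eqref{NL} for ${\bf 1}_{(0,t)}\varphi$, the limit is \eqref{weak}. Next we integrate \eqref{En} over $(0,t)$. Its last term converges by \eqref{NL} for ${\bf 1}_{(0,t)}\Phi$, since $\Psi_n\to\Phi$ in ${\rm C}([0,T],{\rm C}^1(\0))$. Also $J_nF\to F$ in $L_2(0,T;V^{-1})$. Weak lower semicontinuity of the norms on the left-hand side then yields \eqref{EI}.
\end{proof}

\section{Existence of global weak solutions to \eqref{PB}}\label{Sec:3}

It remains to estimate the flat set. For $r\in(0,1]$, $i\in\{1,2\}$, and a function $g$ on $Q_{T+1}$ we define on $Q_T$
\[
\delta_{i,r}g(t,x,z)\coloneqq g(t,x+r{\bf e}_i,z)-g(t,x,z),\qquad\tau_rg(t,x,z)\coloneqq g(t+r^2,x,z)-g(t,x,z),
\]
where ${\bf e}_1,{\bf e}_2$ is the standard basis of $\R^2$, and
\[
\kD_rg\coloneqq r^{-2}\sum_{i=1}^2\big(|\tau_r\delta_{i,r}g|+|\delta_{i,r}^3g|\big).
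\]
The map $g\mapsto\kD_rg$ is subadditive. We denote the linear response to the vertical force by
\[
Z_F(t)\coloneqq\int_0^te^{(t-s)\Delta_h}F_3(s)\dd s.
\]
The standard energy estimate shows that $F\mapsto Z_F$ is continuous from $L_{2,\loc}([0,\infty),V^{-1})$ to ${\rm C}([0,\infty),L_2(\0))$.

\begin{prop}\label{P:flat}
For all data \eqref{data}, every Leray limit satisfies
\[
|S_T|\leq\liminf_{r\to0}\big|\{q\in Q_T\,:\,\kD_r(\Phi_3+Z_F)(q)\leq\eta\}\big|\qquad\text{for all $T,\eta>0$.}
\]
\end{prop}

The right-hand side depends neither on $u_0$ nor on the Leray limit. We derive the proposition from two lemmas and then deduce the main results.

\subsection{The size of the flat set}
The first lemma is a regularity property of the horizontal heat equation.

\begin{lemma}\label{L:reg}
Let $Y_n\in{\rm C}([0,T+1],L_2(\0))$ solve $\p_tY_n-\Delta_hY_n=h_n$ with $h_n\in L_2(Q_{T+1})$, and assume that $Y_n\to Y$ in $L_2(Q_{T+1})$. If the numbers
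\[
c_{j,n}\coloneqq\|P_jh_n\|_{L_1(Q_{T+1})}+\|P_jY_n(0)\|_{L_1(\0)}
\]
satisfy $\sup_n\sum_jc_{j,n}^2<\infty$, then $\kD_rY\to0$ in $L_1(Q_T)$ as $r\to0$.
\end{lemma}
\begin{proof}
Duhamel's formula, the equation, and \eqref{LP1} give
\[
4^j\|P_jY_n\|_{L_1(Q_{T+1})}+\|\p_tP_jY_n\|_{L_1(Q_{T+1})}\leq Cc_{j,n}.
\]
Set $c_j\coloneqq\liminf_nc_{j,n}$. By Fatou's lemma $\sum_jc_j^2<\infty$, so $c_j\to0$. In the limit $n\to\infty$ we get
\[
\|P_jY\|_{L_1(Q_{T+1})}\leq C4^{-j}c_j,\qquad\|\tau_rP_jY\|_{L_1(Q_T)}\leq C\min\{r^2,4^{-j}\}\,c_j.
\]
By \eqref{LP1}, $\|\delta_{i,r}P_jg\|_1\leq C\min\{1,2^jr\}\|P_jg\|_1$ for every $g$. As $\delta_{i,r}Y$ has zero horizontal mean, it follows that
\[
\|\kD_rY\|_{L_1(Q_T)}\leq C\sum_j\min\big\{2^jr,(2^jr)^{-2}\big\}\,c_j.
\]
The sum of the weights is bounded independently of $r$, and each weight tends to zero as $r\to0$. Since $c_j\to0$, the claim follows.
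\end{proof}

The second lemma holds for any measurable function $w$.

\begin{lemma}\label{L:flat}
We have $|\{q\in S_T:\kD_rw(q)\neq0\}|\to0$ as $r\to0$.
\end{lemma}
\begin{proof}
Let $N_r$ be the set of points of $S_T$ at which $\delta_{1,r}w\neq0$ or $\delta_{2,r}w\neq0$. For fixed $(t,z)$, the section of $S_T$ is a disjoint union of at most countably many level sets $L_k$ of $w(t,\cdot,z)$. The section of $N_r$ has measure at most
\[
\sum_{i=1}^2\sum_k|L_k\setminus(L_k-r{\bf e}_i)|.
\]
Translations are continuous in $L_1$. By dominated convergence, first in $k$ and then in $(t,z)$, we get $|N_r|\to0$.

Let $q=(t,x,z)$. Suppose that the six points $q$, $(t+r^2,x,z)$, and $(t,x+mr{\bf e}_i,z)$, with $m,i\in\{1,2\}$, belong to $S_T\setminus N_r$. Then $\delta_{1,r}w$ and $\delta_{2,r}w$ vanish at all of them, so $\kD_rw(q)=0$. The set of $q\in S_T$ for which this supposition fails has measure at most $6|N_r|+o(1)$, again by the continuity of translations.
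\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:flat}]
By \eqref{PBn}, the function $Y_n\coloneqq U_{n,3}-J_nZ_F$ solves
\[
\p_tY_n-\Delta_hY_n=-b_n\cdot\nabla w_n-\p_zp_n+\Delta_h\Psi_{n,3},\qquad Y_n(0)=J_nu_{0,3}.
\]
By \eqref{cv2}, it converges in $L_2(Q_{T+1})$ to $Y\coloneqq w-\Phi_3-Z_F$. The summability assumption of Lemma~\ref{L:reg} follows from \eqref{P2} on $Q_{T+1}$ and from Plancherel's theorem, applied to $\Delta_h\Psi_{n,3}$ and $J_nu_{0,3}$. Hence $\kD_rY\to0$ in $L_1(Q_T)$. Since $\kD_r(\Phi_3+Z_F)\leq\kD_rw+\kD_rY$, we have
\[
S_T\subset\{\kD_r(\Phi_3+Z_F)\leq\eta\}\cup\{q\in S_T:\kD_rw(q)\neq0\}\cup\{\kD_rY>\eta\}.
\]
The measures of the last two sets tend to zero by Lemma~\ref{L:flat} and Chebyshev's inequality.
\end{proof}

Applied to a constant sequence, Lemma~\ref{L:reg} also shows that
\begin{equation}\label{F0}
\kD_rZ_F\to0\quad\text{in $L_1(Q_T)$}\qquad\text{whenever $F\in L_{2,\loc}([0,\infty),H)$.}
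\end{equation}

\subsection{The proof of Theorem~\ref{MT1}}
For $\Phi\in\kC$ and $T,\eta>0$ let
\[
m_{T,\eta}(\Phi)\coloneqq\liminf_{l\to\infty}\big|\{q\in Q_T:\kD_{1/l}\Phi_3(q)\leq\eta\}\big|,
\]
where $l\in\N$. This quantity is nondecreasing in $T$ and $\eta$. Define the Borel set
\[
\mathcal R\coloneqq\Big\{\Phi\in\kC\,:\,\lim_{\eta\to0}m_{T,\eta}(\Phi)=0\text{ for all $T\in\N$}\Big\}.
\]
Let $\Phi\in\mathcal R$, $u_0\in H$, and $F\in L_{2,\loc}([0,\infty),H)$. We have
\[
\{\kD_r(\Phi_3+Z_F)\leq\eta/2\}\subset\{\kD_r\Phi_3\leq\eta\}\cup\{\kD_rZ_F>\eta/2\}.
\]
Hence Proposition~\ref{P:flat} and \eqref{F0} give $|S_T|\leq m_{T,\eta}(\Phi)$ for all $\eta>0$, so $|S_T|=0$. By Theorem~\ref{T:C}, every Leray limit is then a global Leray--Hopf solution.

To prove (i), it thus suffices to show that the process \eqref{noise}, whose paths lie in $\kC$, belongs to $\mathcal R$ almost surely. For fixed $q=(t,x,z)$, the variable $r^{-2}\tau_r\delta_{i,r}\Phi_3(q)$ is a centred Gaussian with variance $\sum_k|r^{-1}\delta_{i,r}\sigma_{k,3}(x,z)|^2$. By Fatou's lemma, the lower limit of this variance as $r\to0$ is at least $\sum_k|\p_i\sigma_{k,3}(x,z)|^2$. Set
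\[
\varrho^2\coloneqq\max_{i\in\{1,2\}}\sum_k|\p_i\sigma_{k,3}|^2.
\]
Then $\varrho>0$ almost everywhere by \eqref{ND}. The bound for the Gaussian density yields
\[
\limsup_{r\to0}\mathbb P\big(\kD_r\Phi_3(q)\leq\eta\big)\leq\min\{1,\eta/\varrho(x,z)\}.
\]
Using the theorems of Fatou and Fubini, we find
\[
\mathbb E\,m_{T,\eta}(\Phi)\leq T\int_\0\min\{1,\eta/\varrho\}\to0\qquad\text{as $\eta\to0$.}
\]
By monotonicity in $\eta$, we conclude that $\Phi\in\mathcal R$ almost surely.

For (ii), let $\mathcal S_n$ be the continuous map $\Phi_n\mapsto u_n$ from Lemma~\ref{L:E}. If $\mathcal K\subset\kC$ is compact, then \eqref{bound} and \cite[Corollary~4]{Si87} show that $\bigcup_n\mathcal S_n(\mathcal K)$ is relatively compact in ${\rm C}([0,\infty),H^{-1}(\0))$. Hence the laws of $(\mathcal S_n(\Phi),\Phi)$ are tight on the Polish space ${\rm C}([0,\infty),H^{-1}(\0))\times\kC$. By the theorems of Prokhorov and Skorokhod, along a subsequence there are copies $(\wt u_n,\wt\Phi_n)$ of these pairs that converge almost surely to some $(\wt u,\wt\Phi)$.

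The graph of $\mathcal S_n$ is closed, so $\wt u_n=\mathcal S_n(\wt\Phi_n)$ almost surely. Thus $\wt u$ is almost surely a Leray limit for the data $(u_0,F,\wt\Phi)$. As $\wt\Phi$ has the law of $\Phi$, it belongs to $\mathcal R$ almost surely, and $\wt u$ is a global Leray--Hopf solution. Finally, by Lemma~\ref{L:E}, $\wt\Phi_n(s+\cdot)-\wt\Phi_n(s)$ is independent of $(\wt u_n,\wt\Phi_n)|_{[0,s]}$. Independence is preserved in the limit, which completes the proof.\qed

\subsection{The proof of Theorem~\ref{MT2}}
For $k\geq1$ let
\[
\mathcal O_k\coloneqq\bigcup_{0<r<1/k}\Big\{F\in\mathbb F\,:\,\big|\{q\in Q_k:\kD_rZ_F(q)\leq1\}\big|<1/k\Big\},\qquad\mathcal G\coloneqq\bigcap_{k\geq1}\mathcal O_k.
\]
For fixed $r$, the map $F\mapsto\kD_rZ_F$ is continuous from $\mathbb F$ to $L_2(Q_k)$, and $g\mapsto|\{g\leq1\}|$ is upper semicontinuous on $L_2(Q_k)$. Hence $\mathcal O_k$ is open and $\mathcal G$ is a $G_\delta$-set. If $F\in\mathcal G$, then Proposition~\ref{P:flat} with $\eta=1$ gives $|S_T|=0$ for all $T$, all $u_0\in H$, and all Leray limits. Theorem~\ref{T:C} then provides a global Leray--Hopf solution.

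It remains to show that $F\coloneqq F_0+\kappa F_*$ belongs to $\mathcal G$, since such forces are dense in $\mathbb F$. With $M_j\coloneqq2^{j^2}$ we have
\[
Z_{F_*}(t,x,z)=\sum_{l\geq1}\frac{l}{M_l^2}\big(1-e^{-M_l^2t}\big)\cos(M_lx_1).
\]
We apply $r_j^{-2}\delta_{1,r_j}^3$ with $r_j\coloneqq\pi/M_j$. The terms with $l>j$ are annihilated, because $M_l/M_j$ is an even integer. On the term with $l=j$, the operator $\delta_{1,r_j}$ acts as multiplication by $-2$. The terms with $l<j$ contribute at most
\[
r_j^{-2}\sum_{l<j}\frac{l}{M_l^2}(M_lr_j)^3\leq\pi j^22^{1-2j}\leq C.
\]
Consequently,
\[
\kD_{r_j}Z_F\geq|\kappa|\Big(\frac{8j}{\pi^2}\big(1-e^{-M_j^2t}\big)|\cos(M_jx_1)|-C\Big)-\kD_{r_j}Z_{F_0}.
\]
The distribution of $\cos(M_jx_1)$ does not depend on $j$ and has no atoms, and the last term tends to zero by \eqref{F0}. It follows that $|\{q\in Q_k:\kD_{r_j}Z_F(q)\leq1\}|\to0$ as $j\to\infty$, for every $k$. Hence $F\in\mathcal G$.\qed

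\end{document}
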